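\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\rk}{rk}
\def\R{\mathbb{R}}
\def\Fur{\mathcal{F}}
\def\cN{\mathcal{N}}
\def\cP{\mathcal{P}}
\def\cK{\mathcal{K}}
\def\cO{\mathcal{O}}
\def\fu{\mathfrak{u}}
\def\fs{\mathfrak{s}}
\def\eps{\varepsilon}

\begin{document}

\begin{abstract}
We study the Fourier integral operators $e^{2\pi it\phi(D)}$, assuming only that the Hessian of the smooth phase $\phi$ has rank at most $r$. We show that the graph of $\phi$ decouples in $\ell^p(L^p)$, with the natural volume weights, into boxes on which the phase is essentially linear, for $2\leq p\leq 2(r+2)/r$. This range is sharp and does not depend on the dimension. The rank may drop on an arbitrary set, and no smooth factorization condition is required. For convex phases we also obtain local smoothing estimates of sharp order, on Lebesgue and Fourier Lebesgue spaces, for $p\geq 2(r+2)/r$.
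\end{abstract}

\title[Decoupling under a rank condition]{Decoupling and local smoothing for Fourier integral operators under a rank condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Consider a smooth real-valued phase $\phi$ on an open subset of $\R^d$, and the Fourier integral operators (FIOs)
\[
e^{2\pi it\phi(D)}f(x)=\int e^{2\pi i(x\xi+t\phi(\xi))}\hat f(\xi)\,d\xi ,
\]
acting on functions with spectrum in that set. We fix an integer $r\geq1$, set $p_r=2(r+2)/r$, and assume that
\begin{equation}\label{rank}
\rank d^2\phi(\xi)\leq r\quad\text{for every }\xi .
\end{equation}

At a fixed time the role of the rank is well known. Seeger, Sogge and Stein \cite{sss} showed that it lowers the loss of derivatives of a FIO on $L^p$ to $r|1/2-1/p|$. Nicola \cite{nicola} proved the analogue on the Fourier Lebesgue spaces $\Fur L^p$, normed by $\|g\|_{\Fur L^p}=\|\hat g\|_{L^p}$, where the Hessian is taken in the space variables. Both results assume a \emph{smooth factorization condition}: the gradient of the phase is constant on the fibers of a smooth affine fibration of codimension $r$. The fibers are used to cut the domain into boxes on which the phase is essentially linear. Such a fibration exists where the rank equals $r$ \cite{hn}, but it need not extend across the set where the rank drops; see \cite{ruz}. For example, Perazzo's cubic $\xi_1\xi_4^2+\xi_2\xi_4\xi_5+\xi_3\xi_5^2$ satisfies \eqref{rank} with $r=4$, and its fibers are the lines of direction $(\xi_5^2,-2\xi_4\xi_5,\xi_4^2,0,0)$.

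When $t$ is also regarded as a variable, the contributions of the different boxes cancel one another. This cancellation is measured by the decoupling inequalities of Wolff \cite{wolff} and Bourgain and Demeter \cite{bd15,bd17}, which require a lower bound on the curvature. In this paper we show that the upper bound \eqref{rank} alone determines the range of exponents in which decoupling holds.

\begin{definition}\label{boxes}
Let $Q=[-1,1]^d$. A \emph{box} is a set $\theta=A_\theta Q$, where $A_\theta$ is an affine bijection of $\R^d$. We write $\lambda\theta=A_\theta(\lambda Q)$ and $|\theta|=|\det A_\theta|$, and we set
\begin{gather*}
\omega_\phi(\theta)=\sup_{2Q}\|d^2(\phi\circ A_\theta)\|,\\
\cN_\sigma(\phi,\theta)=\{(\xi,\tau)\in\R^{d+1}:\ \xi\in2\theta,\ |\tau-\phi(\xi)|\leq\sigma\}.
\end{gather*}
The box is \emph{$\delta$-flat} if $\omega_\phi(\theta)\leq\delta$. In that case $\phi$ is within $C_d\delta$ of an affine function on $2\theta$.
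\end{definition}

\begin{theorem}\label{main}
Let $\eps>0$ and $B,L\geq1$. There exist $N=N(d,\eps)$ and $C=C(d,r,\eps,B,L)$ with the following property. Suppose that $\|\phi\|_{C^N(2Q)}\leq B$, that \eqref{rank} holds on $2Q$, and that $0<\delta<1$. Then $Q$ is covered by a finite family $\cP$ of $\delta$-flat boxes, with $2\theta\subset2Q$, such that
\begin{equation}\label{dec}
\Big\|\sum_{\theta\in\cP}f_\theta\Big\|_{L^p(\R^{d+1})}^p\leq C\delta^{-\eps}\sum_{\theta\in\cP}|\theta|^{1-p/2}\|f_\theta\|_{L^p(\R^{d+1})}^p,\qquad 2\leq p\leq p_r,
\end{equation}
whenever $\supp\hat f_\theta\subset\cN_{L\delta}(\phi,\theta)$ for every $\theta$.
\end{theorem}

The case $p=2$ shows that the boxes have overlap $O(\delta^{-\eps})$. For boxes of equal volume, $|\theta|^{-1}$ is essentially their number, and \eqref{dec} is the usual $\ell^p(L^p)$ decoupling inequality.

The range in \eqref{dec} is sharp for every phase whose Hessian attains the rank $r$ in $Q$, however the flat boxes are chosen. Indeed, let the rank be $r$ on a closed ball $B_0\subset Q$. Taking $r$-th exterior powers in the flatness condition, we see that the boxes meeting $B_0$ satisfy $|\theta|\lesssim\delta^{r/2}$. Split $B_0$ into disjoint sets $E_\theta\subset\theta$, and let $\hat f_\theta$ be the indicator function of $\{\xi\in E_\theta,\ |\tau-\phi(\xi)|\leq\delta\}$. Then $|\sum f_\theta|\gtrsim\delta$ near the origin, whereas $\|f_\theta\|_p^p\lesssim(\delta|E_\theta|)^{p-1}$ by the Hausdorff--Young inequality. Hence \eqref{dec} gives $\delta\lesssim\delta^{-\eps}\delta^{r(p-2)/4}$, which forces $p\leq p_r$.

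For convex phases we can also control the number of boxes. This leads to a local smoothing estimate in the sense of Sogge \cite{sogge}: averaging in time gains $1/p$ derivatives over the order in \cite{nicola,sss}.

\begin{theorem}\label{convex}
Let $\phi\in C^\infty(\Omega)$ satisfy \eqref{rank} and $d^2\phi\geq0$ on an open set $\Omega$, and let $\chi\in C_0^\infty(\Omega)$. Then, for $p_r\leq p<\infty$, $\eps>0$ and $\lambda\geq1$,
\begin{equation}\label{ls}
\Big(\int_0^1\|\chi e^{2\pi i\lambda t\phi}g\|_{\Fur L^p}^p\,dt\Big)^{1/p}\lesssim\lambda^{r(\frac12-\frac1p)-\frac1p+\eps}\|g\|_{\Fur L^p}.
\end{equation}
\end{theorem}

Suppose in particular that $\Omega$ is a cone and $\phi$ is positively homogeneous of degree $1$. Let $a(\xi)$ be a symbol of order $m$, supported away from the origin in a closed subcone. Summing \eqref{ls} over dyadic frequencies, we see that the FIO $f\mapsto e^{2\pi it\phi(D)}a(D)f$ is bounded from $L^p(\R^d)$ to $L^p(\R^d\times[0,1])$ if
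\[
m<-r\Big(\frac12-\frac1p\Big)+\frac1p,\qquad p_r\leq p<\infty .
\]
The exponent in \eqref{ls} cannot be lowered if the rank equals $r$ at a point where $\chi\neq0$. To see this, take $g=\chi_0e^{-\pi i\lambda\phi}$, with $\chi_0$ a bump function at that point. Stationary phase in $r$ variables gives $\|g\|_{\Fur L^p}\lesssim\lambda^{-r(1/2-1/p)}$, while the integrand in \eqref{ls} is $\gtrsim1$ for $|t-1/2|\ll\lambda^{-1}$.

Decoupling with degenerate curvature has been studied by Kemp \cite{kemp} and by Li and Yang \cite{ly1,ly2,ly3}. The closest work is \cite{ly3}. There Li and Yang conjecture that every smooth graph decouples into flat boxes for $p\leq p_d$. They prove this for $d\leq3$, and reduce the general case to polynomials with $\det d^2\phi\equiv0$. For such polynomials in three variables they obtain the larger range $p\leq4=p_2$, by means of a classification which is not available in higher dimensions. Our subject is this dependence on the rank, for all $d$ and $r$.

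Our results have two limitations. First, the inequalities in \cite{ly3} are normalized by the cardinality of $\cP$ rather than by volumes, and we do not prove \eqref{dec} in that normalization. Second, without convexity we do not control the volumes in \eqref{dec} well enough to deduce \eqref{ls}, which remains open for indefinite Hessians in the range $p\geq p_r$.

The method of \cite{ly1,ly2,ly3} is to decouple first a neighborhood of the set where the rank drops, regarded as a hypersurface of $\R^d$. This cannot give the exponent $p_r$, because that set may have more than $r$ curvatures. For instance, let $\phi(x,y,z)$, with $x,y\in\R^n$ and $z\in\R$ small, be the critical value of
\[
\R^n\ni t\longmapsto tx-|t|^2/2+(z+ty)^3/3 .
\]
Then $\nabla\phi=(t,\mu^2t,\mu^2)$ with $\mu=z+ty$, so that $r=n+1$. The rank drops on the hypersurface $z+xy=0$, which has $2n$ non-zero principal curvatures.

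Our strategy is to discard most of the degenerate set by a blow-up argument, in the spirit of Federer's dimension reduction \cite{federer}. We argue by induction on the dimension of the orbit of a polynomial phase under the affine group. The inductive hypothesis takes care of every point except the fixed points of contracting symmetries of the phase. The main step is an algebraic result, proved in the Appendix: unless the rank is constant, these points lie on the graph of a polynomial in $d-1$ variables \emph{whose Hessian again has rank at most $r$}. The reduction from smooth to polynomial phases, and the idea of approximating a rescaled phase by a more degenerate one, come from \cite{ly1,ly2}.

\medskip\noindent{\bf Notation.} We write $A\lesssim B$, or $A=O(B)$, if $|A|\leq CB$ with a constant independent of the scales and of the functions being estimated, and $A\asymp B$ if $A\lesssim B\lesssim A$. If $\omega_\phi(\theta)>0$, we set
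\[
\phi_\theta=(\phi\circ A_\theta-\ell)/\omega_\phi(\theta),
\]
where $\ell$ is the first order Taylor polynomial of $\phi\circ A_\theta$ at $0$. A polynomial $P$ is \emph{normalized} if $P(0)=0$, $\nabla P(0)=0$ and $\omega_P(Q)=1$. The \emph{rank} of a function is the maximal rank of its Hessian.

\section{Preliminary results on decoupling}

We collect here the analytic tools. For $s\geq0$ set
\[
\beta_s=\max\{s(p/2-1),\ s(p-2)-2\}.
\]
For $s\geq1$, the first term is the larger one exactly when $p\leq p_s$. The following is the $\ell^p$ decoupling theorem of \cite{bd17}, with additional variables $v$ which are handled by Fubini's theorem.

\begin{theorem}\label{bd}
Let $G$ be a non-degenerate quadratic form on $\R^s$, $1\leq s\leq d$. Let $2\leq p<\infty$, $L\geq1$ and $0<\kappa<1$, and let $u_j\in\R^s$ be $\kappa/L$-separated points with $|u_j|\leq L$. If $\hat f_j$ is supported in
\[
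\{(u,v,\tau)\in\R^s\times\R^{d-s}\times\R:\ |u-u_j|\leq L\kappa,\ |\tau-G(u)|\leq L\kappa^2\},
\]
then $\|\sum f_j\|_p^p\leq C_\eps\kappa^{-\beta_s-\eps}\sum\|f_j\|_p^p$ for every $\eps>0$. The constant is uniform when $G$ and $p$ vary in compact sets.
\end{theorem}

The iteration of Pramanik and Seeger \cite{ps} extends this to phases of constant rank.

\begin{lemma}\label{const}
Let $\psi$ be smooth near $\xi_0$, with Hessian of constant rank $s\geq1$. There is a neighborhood $\Omega$ of $\xi_0$ with the following property. If the points $x_j\in\nabla\psi(\Omega)$ are $\rho$-separated, $0<\rho<1$, and $\hat f_j$ is supported in
\[
\{(\xi,\tau):\ \xi\in\Omega,\ |\nabla\psi(\xi)-x_j|\leq L\rho,\ |\tau-\psi(\xi)|\leq L\rho^2\},
\]
then $\|\sum f_j\|_p^p\leq C_{\eps,L}\,\rho^{-\beta_s-\eps}\sum\|f_j\|_p^p$, locally uniformly in $p\geq2$.
\end{lemma}

\begin{proof}
Choose linear coordinates $\xi=(u,v)\in\R^s\times\R^{d-s}$ in which $d_u^2\psi$ is invertible near $\xi_0$. Then $y=\nabla_u\psi$ and $v$ are local coordinates, and $\nabla\psi$ depends on $y$ alone. The function $\psi^*(y,v)=yu-\psi$ satisfies $\nabla_v\psi^*=-\nabla_v\psi$, hence it is affine in $v$. So is $u(y,v)=\nabla_y\psi^*$. Thus $\nabla\psi$ is constant on the affine fibers $u=u(y,\cdot)$. The points $y_j$ corresponding to the $x_j$ are $\gtrsim\rho$-separated.

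Fix a small $\kappa$, with $1/\kappa$ an integer. At the price of a constant depending on $\kappa$, we can assume that the $y_j$ lie in a cube of side $\kappa^2$ and, by a smooth partition of unity in $v$, that $|v-v_0|\leq\kappa^2$ on all the supports. For a cube $I$ write $f_I=\sum_{y_j\in I}f_j$. Let $I$ have side $\mu$, with $\rho/\kappa\leq\mu\leq\kappa^2$, and let $y_0$ be one of the $y_j\in I$. Put
\[
u'=u-u(y_0,v),\qquad\tau'=\tau-\ell(\xi),
\]
where $\ell$ is the affine function tangent to $\psi$ along the fiber $y=y_0$. This change of variables is affine. With $J=\partial_yu(y_0,v_0)=(d_u^2\psi)^{-1}$, Taylor's formula gives, on the support of $\hat f_I$,
\[
u'=J(y-y_0)+O(\kappa^2\mu),\qquad\tau'=\tfrac12\langle J^{-1}u',u'\rangle+O(\kappa^2\mu^2),
\]
with constants independent of $\kappa$. We apply Theorem \ref{bd} in the variables $(u'/\mu,v,\tau'/\mu^2)$ and obtain
\[
\|f_I\|_p^p\leq C_\eps\kappa^{-\beta_s-\eps/2}\sum_{I'}\|f_{I'}\|_p^p,
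\]
where $I'$ runs over a partition of $I$ into cubes of side $\kappa\mu$. Choose $\kappa$ so that $C_\eps\leq\kappa^{-\eps/2}$, and iterate until $\mu<\rho/\kappa$. Each cube then contains a bounded number of points $y_j$.
\end{proof}

In the rest of this section and in the next one we fix $\eps>0$ and put $\gamma=p/2-1+\eps$. All inequalities are meant for every $p\in[2,p_r]$.

\begin{definition}\label{negl}
Let $P$ be a polynomial. A compact set $K\subset\R^d$ is \emph{negligible} for $P$ if, for every $\eta>0$, there exist $\sigma>0$ and finitely many boxes $\theta$ of diameter at most $\eta$, covering a neighborhood of $K$, such that
\begin{equation}\label{step}
\Big\|\sum f_\theta\Big\|_p^p\leq\eta\sum|\theta|^{-\gamma}\|f_\theta\|_p^p\quad\text{whenever }\supp\hat f_\theta\subset\cN_\sigma(P,\theta).
\end{equation}
\end{definition}

It is enough that the diameters stay bounded as $\eta\to0$. Indeed, cutting each box into $n^d$ congruent boxes multiplies the constant by at most $n^{d(p-1)}$, by H\"older's inequality. The notion is invariant under affine changes of coordinates.

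By the triangle inequality, finite unions of negligible sets are negligible. Hence $K$ is negligible if each of its points has a negligible neighborhood. Similarly, $K$ is negligible if there is a negligible $K_1$ such that all compact subsets of $K\setminus K_1$ are negligible.

\begin{lemma}\label{regular}
If $d^2P$ has constant rank $s$, $1\leq s\leq r$, then every compact set is negligible for $P$.
\end{lemma}

\begin{proof}
We use the coordinates in the proof of Lemma \ref{const}. A fixed neighborhood of $\xi_0$ is covered by the boxes
\[
\theta_j=\{|v-v_0|_\infty\leq c,\ |u-u(y_j,v)|_\infty\leq C\rho\},\qquad y_j\in\rho\mathbb{Z}^s,
\]
and $|\theta_j|\asymp\rho^s$. Since $p\leq p_r\leq p_s$, Lemma \ref{const}, with $\eps/2$ in place of $\eps$, gives \eqref{step} with $\sigma=\rho^2$ and $\eta\lesssim\rho^{\eps/2}$.
\end{proof}

\begin{lemma}\label{iter}
Let $\cK$ be a compact set of polynomials of degree at most $k$, for each of which $Q$ is negligible. There is $c>0$ with the following property. If $\phi_\theta$ is within $c$ of $\cK$ in $C^2(2Q)$, then $\theta$ is covered by finitely many boxes $\theta'$, with $2\theta'\subset2\theta$ and $c|\theta|\leq|\theta'|\leq|\theta|/2$, such that
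\[
\Big\|\sum f_{\theta'}\Big\|_p^p\leq\frac12\sum\Big(\frac{|\theta'|}{|\theta|}\Big)^{-\gamma}\|f_{\theta'}\|_p^p
\]
whenever $\supp\hat f_{\theta'}\subset\cN_{c\,\omega_\phi(\theta)}(\phi,\theta')$.
\end{lemma}

\begin{proof}
By affine invariance we can take $\theta=Q$ and $\phi=\phi_\theta$. For $P\in\cK$ apply Definition \ref{negl} with $\eta=1/2$, and discard the boxes which do not meet $Q$. The same boxes work, with $\sigma/2$ in place of $\sigma$, for every function within $\sigma/2$ of $P$ on $2Q$. By compactness, finitely many $P$ suffice.
\end{proof}

Since the doubled boxes are nested, Lemma \ref{iter} can be iterated. At each stage one applies it to the sums of the final functions over the descendants of each $\theta'$.

\section{Proof of the main result (Theorem \ref{main})}

We call $\xi$ a \emph{self-similar point} of a polynomial $P$ if it is the fixed point of an affine bijection $A$, with linear part of norm less than $1$, such that $P\circ A-cP$ is affine for some $c>0$.

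\begin{proposition}\label{selfsim}
Let $P$ be a non-affine polynomial of rank at most $r$. Then either $d^2P$ has constant rank or, in suitable affine coordinates, all the self-similar points of $P$ lie on the graph $x_d=h(x_1,\ldots,x_{d-1})$ of a polynomial $h$ of rank at most $r$.
\end{proposition}

\begin{proof}
We can assume that $0$ is a self-similar point and that $P(0)=0$, $\nabla P(0)=0$. Then $P\circ A=cP$ for a linear contraction $A$. By the Jordan decomposition, the same holds for the semisimple part of $A$. Write $\R^d=\bigoplus_{w>0}V_w$, where $V_w$ collects the generalized eigenspaces of $A$ with eigenvalues of modulus $e^{-w}$. Choose coordinates $x_i$ adapted to this splitting, with weights $w_1\leq\ldots\leq w_d$, and give $x_i$ the degree $w_i$. Every monomial of $P$ then has degree $W=-\log c$. From now on, degree and homogeneity refer to these weights. The Euler field $\sum w_ix_i\partial_i$ multiplies $P$ by $W$.

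An affine vector field has \emph{weight} $a$ if it lowers the degree of homogeneous polynomials by $a$. Let $\fu$ be the Lie algebra spanned by the fields $Y$ of positive weight for which $YP$ is affine. We will prove in the Appendix the following fact.
\begin{equation}\label{key}
\parbox{0.84\textwidth}{\emph{If $d^2P$ does not have constant rank, there is a non-constant homogeneous polynomial $g$, of rank at most $r$, with $Yg=0$ for all $Y\in\fu$.}}
\end{equation}
Choose such a $g$ depending on $x_1,\ldots,x_j$ only, with $j$ as small as possible. Write $g=\sum_{i\leq m}x_j^ig_i(x')$, where $x'=(x_1,\ldots,x_{j-1})$, $m\geq1$ and $g_m\neq0$. For $Y\in\fu$, the function $Yx_i$ involves only variables of weight less than $w_i$. Hence $Y$ commutes with $\partial_j$ on polynomials in $x_1,\ldots,x_j$, and $\fu$ annihilates all the $\partial_j^ig$.

Now $d^2g_m=\lim_{x_j\to\infty}x_j^{-m}d_{x'}^2g$ has rank at most $r$. By the minimality of $j$, $g_m$ is constant, say $g_m=1$. It follows that $d^2g_{m-1}=\lim_{x_j\to\infty}x_j^{1-m}d_{x'}^2g$ has rank at most $r$ as well. With $h=-g_{m-1}/m$ we have $\partial_j^{m-1}g=m!(x_j-h)$. Thus $x_j-h$ is annihilated by $\fu$ and vanishes at $0$.

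Let $\mathfrak{g}$ be the Lie algebra of the affine fields $Y$ such that $YP\in\R P$ modulo affine functions, and let $\Gamma$ be the corresponding connected group. Since $\mathfrak{g}$ contains the Euler field, it is graded by the weight. Its part of positive weight is $\fu$, and the remaining part vanishes at $0$. Therefore the analytic function $\Gamma\ni A\mapsto(x_j-h)(A(0))$ vanishes near the identity, hence identically. If $\xi$ is any self-similar point, the Euler field constructed at $\xi$ belongs to $\mathfrak{g}$, and its backward flow carries $0$ to $\xi$ in the limit. So $x_j-h$ vanishes at $\xi$. It remains to relabel the coordinates.
\end{proof}

We now prove Theorem \ref{main} by induction on $d$. We assume that it holds in dimension $d-1$, for all $\eps,B,L$; for $d=1$ this assumption is void.

\medskip\noindent{\bf Graphs of rank at most $r$ are negligible.}
Let $Z=\{x_d=h(x')\}$, where $h$ is a polynomial of rank at most $r$. We claim that every compact $K\subset Z$ is negligible for every polynomial $P$. If $d=1$, then $Z$ is a point, and we cover it by a single short interval.

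If $d>1$, we can assume that $K$ lies over the interior of $[-1,1]^{d-1}$. Apply Theorem \ref{main} to $h$, with $\eps/2$ in place of $\eps$ and $L=5C_{d-1}$. For each resulting box $\theta'$, let $\ell$ be the tangent affine function at its center, so that $|h-\ell|\leq C_{d-1}\delta$ on $2\theta'$. Set
\[
\theta=\{x:\ x'\in\theta',\ |x_d-\ell(x')|\leq2C_{d-1}\delta\}.
\]
These boxes have bounded diameter and cover a neighborhood of $K$. Moreover $2\theta\subset\cN_{L\delta}(h,\theta')$ and $|\theta|\asymp\delta|\theta'|$. By Fubini's theorem, \eqref{dec} for $h$ applies to functions $f_\theta$ on $\R^{d+1}$ with spectrum in $2\theta\times\R$. Since
\[
\delta^{-\eps/2}|\theta'|^{1-p/2}\lesssim\delta^{\eps/2}|\theta|^{-\gamma},
\]
the claim follows by letting $\delta\to0$.

\medskip\noindent{\bf Polynomial phases.}
We show that every compact set is negligible for every non-affine polynomial $P$ of rank at most $r$ and ordinary degree at most $k$.

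Regard $P$ as an element of the space of polynomials of degree at most $k$ modulo affine functions. Consider its orbit
\[
\cO=\{cP\circ A:\ c>0,\ A\text{ an affine bijection}\}.
\]
The orbit is semialgebraic and homogeneous, hence locally closed. Therefore the map $(c,A)\mapsto cP\circ A$ is open onto $\cO$. The frontier $\overline{\cO}\setminus\cO$ is closed and invariant, and has dimension less than $\dim\cO$ \cite[Proposition 2.8.13]{bcr}. Let $\cK$ be the compact set of normalized polynomials in the frontier. They have rank at most $r$. Arguing by induction on $\dim\cO$, we can assume that $Q$ is negligible for each of them. Let $c$ be given by Lemma \ref{iter}.

By Lemma \ref{regular} we can assume that the rank of $d^2P$ is not constant. By Proposition \ref{selfsim}, the self-similar points then lie on a graph $Z$ whose compact subsets are negligible. It suffices to show that each $\xi_0\notin Z$ has a negligible neighborhood.

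We claim that $P_\theta$ is within $c$ of $\cK$ for all boxes $\theta$ contained in a sufficiently small neighborhood of $\xi_0$. Otherwise there are boxes $\theta_n$ shrinking to $\xi_0$ such that $P_{\theta_n}$ converges to a normalized polynomial outside $\cK$. The limit then belongs to $\cO$. By openness, $P_{\theta_n}=c_nP\circ A_n$ modulo affine functions, where $A_n$ converges to an affine bijection. Hence $A_{\theta_n}A_n^{-1}$ preserves $P$ up to a positive factor and an affine function. Its linear part tends to $0$, and its value at $0$ tends to $\xi_0$. Its fixed point is therefore a self-similar point for large $n$, and tends to $\xi_0$. This is impossible, because $Z$ is closed.

Take a small cube $\theta_0$ centered at $\xi_0$. By the claim, Lemma \ref{iter} can be applied to $\theta_0$ and to all of its descendants. After $n$ generations we obtain a cover of $\theta_0$ by boxes contained in $2\theta_0$, which satisfies \eqref{step} with $\eta=2^{-n}$ and some $\sigma>0$. Thus $\frac12\theta_0$ is negligible.

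\medskip\noindent{\bf Smooth phases.}
It suffices to prove \eqref{dec} for small $\delta$, with a loss $\delta^{-C\eps}$ where $C$ depends only on $d$. Choose $k\geq\max\{2/\eps,d,2\}$, and $N\geq k+1$ large enough for the theorem in dimension $d-1$. Let $\cK$ now be the set of all normalized polynomials of degree at most $k$ and rank at most $r$. Let $c$ be given by Lemma \ref{iter}.

We start by cutting $Q$ into cubes of side $\asymp\delta^\eps$, which costs $\delta^{-C\eps}$ by H\"older's inequality. Let $\theta$ be a box of diameter $\lesssim\delta^\eps$. Then
\begin{equation}\label{taylor}
\phi\circ A_\theta=\text{a polynomial of degree at most }k\ +\ O(\delta^2)\quad\text{in }C^{k+1}(2Q).
\end{equation}
If $\omega_\phi(\theta)\geq\delta$, it follows that $\phi_\theta$ is within $O(\delta)$ of a bounded set of polynomials. Any limit of such functions as $\delta\to0$ belongs to $\cK$, because \eqref{rank} is preserved under $C^2$ limits. Hence $\phi_\theta$ is within $c$ of $\cK$ once $\delta$ is small, uniformly in $\phi$ and $\theta$.

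We can therefore iterate Lemma \ref{iter}, stopping at a box $\theta$ as soon as
\[
\omega_\phi(\theta)\leq L\delta/c\qquad\text{or}\qquad|\theta|\leq\delta^d .
\]
All the final boxes satisfy $|\theta|\geq c\delta^d$, so that $|\theta|^{-\gamma}\lesssim\delta^{-d\eps}|\theta|^{1-p/2}$. Thus they satisfy \eqref{dec} with the loss $\delta^{-C\eps}$. It remains to make them flat.

A box with $\omega_\phi(\theta)\lesssim\delta$ is cut into a bounded number of congruent $\delta$-flat boxes, at a constant cost. If $d=1$, all the final boxes are of this kind.

Suppose then that $d>1$ and $|\theta|\leq\delta^d$. By the singular value decomposition of $A_\theta$, we can cover $\theta$ by a bounded number of rectangular boxes of smaller volume, whose doubles lie in $2\theta$. So we can assume that $\theta$ is rectangular, and that its last edge has length $\lesssim\delta$. The function $\phi'(x')=\phi(A_\theta(x',0))$ has rank at most $r$ and bounded $C^N$ norm, and $\phi\circ A_\theta-\phi'=O(\delta)$ in $C^2(2Q)$. Apply the theorem in dimension $d-1$ to $\phi'$, with a larger value of $L$, and replace $\theta$ by the boxes $A_\theta(\theta'\times[-1,1])$. These are $O(\delta)$-flat and have volume $|\theta||\theta'|$. By Fubini's theorem the two inequalities combine to give \eqref{dec}. A last bounded subdivision makes the boxes $\delta$-flat.

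This concludes the proof of Theorem \ref{main}.

\section{Proof of Theorem \ref{convex}}

Fix $p\geq p_r$ and $\eps>0$, and put $\beta=r(p-2)-2$. Then $\beta_s\leq\beta$ for $0\leq s\leq r$. The point of convexity is that the level sets of the gradient are affine, whatever the rank. We use them to obtain the following substitute for Definition \ref{negl}.

\begin{lemma}\label{convexstep}
Let $P$ be a normalized polynomial of rank at most $r$ which is convex on $2Q$. There exist $\sigma>0$, finitely many boxes $\theta_i$ with $2\theta_i\subset2Q$ and $\omega_i:=\omega_P(\theta_i)\leq1/4$, constants $c_i$, and functions $m_i\in C_0^\infty(\theta_i)$ with $\sum m_i=1$ on $Q$, such that
\begin{gather}
\Big\|\sum F_i\Big\|_p^p\leq\sum c_i\|F_i\|_p^p\quad\text{if }\supp\hat F_i\subset\cN_\sigma(P,\theta_i),\label{c1}\\
\sum c_i(2\omega_i)^{\beta/2+\eps}\|m_i(D)f\|_p^p\leq\|f\|_p^p\quad\text{for }f\in L^p(\R^d).\label{c2}
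\end{gather}
\end{lemma}

\begin{proof}
Let $\Omega_0$ be the interior of $2Q$. For $x\in\Sigma:=\nabla P(\Omega_0)$, the set $\{\xi\in\Omega_0:\nabla P(\xi)=x\}$ is convex. Since $P$ is a polynomial, this set equals $F_x\cap\Omega_0$ for an affine subspace $F_x$. The set $\Sigma$ has dimension at most $r$, and the map $x\mapsto F_x$ is semialgebraic. Hence $\Sigma$ is a finite union of smooth manifolds, on each of which $F_x$ has constant dimension and depends smoothly on $x$ \cite[Chapter 9]{bcr}.

Let $\xi_0\in Q$, and let $\Sigma_0$ be the manifold containing $x_0=\nabla P(\xi_0)$. Call $s\leq r$ its dimension. For $x\in\Sigma_0$ let $\ell_x$ be the affine function tangent to $P$ along $F_x$. For small $h$ we have $\ell_x(\xi_0+h)\leq P(\xi_0+h)\leq\ell_{x_0}(\xi_0+h)+C|h|^2$. Taking $h=(x-x_0)/(2C)$ gives
\[
\ell_x(\xi_0)-\ell_{x_0}(\xi_0)\leq-|x-x_0|^2/(4C).
\]
So $\Sigma_0\ni x\mapsto\ell_x(\xi_0)$ has a non-degenerate maximum at $x_0$. By the implicit function theorem, the local maximum $\psi(\xi)=\max_x\ell_x(\xi)$ is smooth near $\xi_0$, and $\nabla\psi$, which is the maximum point, is a submersion into $\Sigma_0$. Thus $d^2\psi$ has constant rank $s$. Moreover $\psi=P$ and $\nabla\psi=x$ on $F_x$, near $\xi_0$.

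Let $K$ be a small compact neighborhood of $\xi_0$ in $Q\cap(\nabla P)^{-1}(\Sigma_0)$. For small $\rho$ choose a maximal $\rho$-separated set of points $x_i\in\nabla P(K)$. Let $\theta_i$ be a box centered on $F_{x_i}$ near $\xi_0$, with edges of a fixed small length along $F_{x_i}$ and of length $C\rho$ in the orthogonal directions. For $C$ large, the boxes $\frac12\theta_i$ cover a neighborhood of $K$. On $2\theta_i$ we have
\[
|\nabla P-x_i|+|\nabla\psi-x_i|\lesssim\rho,\qquad|P-\ell_{x_i}|+|\psi-\ell_{x_i}|\lesssim\rho^2 .
\]
In particular each box meets a bounded number of the others, and $\omega_i\lesssim\rho^2$ because $P$ is a polynomial. Lemma \ref{const} gives \eqref{c1} with $\sigma=\rho^2$ and $c_i=C\rho^{-\beta-\eps}$. If $s=0$ there is only one box, and this is trivial.

Let $\chi_0\in C_0^\infty(Q)$ satisfy $0\leq\chi_0\leq1$ and $\chi_0=1$ on $\frac12Q$. Put $\chi_i=\chi_0\circ A_{\theta_i}^{-1}$ and $m_i=\chi_i\prod_{l<i}(1-\chi_l)$. Then $\sum m_i=1$ near $K$. Only a bounded number of factors matter in each $m_i$, so $\|m_i\|_{\Fur L^1}\lesssim1$. Interpolating between $L^2$ and $L^\infty$ we get $\sum\|m_i(D)f\|_p^p\lesssim\|f\|_p^p$. Therefore the left-hand side of \eqref{c2} is $\lesssim\rho^\eps\|f\|_p^p$.

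Finally, $Q$ is covered by a sequence $K_1,K_2,\ldots$ of such sets. We choose the corresponding $\rho_n$ one after the other. In the $n$-th family we multiply each $c_i$ by $2^{n(p-1)}$, and each $m_i$ by $\prod_{l<n}(1-M_l)$, where $M_l$ is the sum of the original functions of the $l$-th family. This product is a fixed $L^p$ multiplier. So for $\rho_n$ small the $n$-th family contributes at most $2^{-n}\|f\|_p^p$ to \eqref{c2}. Since $M_n=1$ near $K_n$, finitely many families give a partition of unity on $Q$. H\"older's inequality yields \eqref{c1} for their union.
\end{proof}

Put $\delta=1/\lambda$, which we can assume to be small. Let $w$ be a Schwartz function with $|w|\geq1$ on $[0,1]$ and $\supp\hat w\subset[-1,1]$, and set
\[
Uf(x,t)=w(\delta t)e^{2\pi it\phi(D)}f(x).
\]
For a box $\theta$, let $\Lambda(\theta)$ be the best constant in $\|Uf\|_p^p\leq\Lambda(\theta)\|f\|_p^p$ for $\supp\hat f\subset\theta$. We claim that
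\begin{equation}\label{claim}
\Lambda(\theta)\lesssim\delta^{-1}\max\{1,\omega_\phi(\theta)/\delta\}^{\beta/2+\eps}
\end{equation}
for all boxes of diameter $\lesssim\delta^\eps$ near $\supp\chi$. Since $1+\beta/2=r(p/2-1)$, \eqref{ls} then follows by a smooth partition of $\supp\chi$ into cubes of side $\delta^\eps$ and a rescaling of $t$, with $C\eps$ in place of $\eps$.

Choose $k$ as in \eqref{taylor}, and let $C_0$ be a large constant. Suppose first that $\omega_\phi(\theta)\leq C_0\delta$. By \eqref{taylor}, the derivatives of $\phi\circ A_\theta$ of orders $2,\ldots,d+1$ are $O(\delta)$. Hence $e^{2\pi it\phi}$ agrees on $\theta$ with a function of $\Fur L^1$ norm $\lesssim(1+\delta|t|)^{d+1}$, and \eqref{claim} holds.

Suppose now that $\omega_\phi(\theta)>C_0\delta$. As in the previous section, for small $\delta$ the function $\phi_\theta$ is as close as we please to the compact set of polynomials of degree at most $k$ considered in Lemma \ref{convexstep}. The boxes given by that lemma for $P$ also serve for every $\psi$ close enough to $P$ in $C^2(2Q)$: \eqref{c1} holds with $\sigma/2$ in place of $\sigma$, and $\omega_\psi(\theta_i)\leq2\omega_i$. By compactness only finitely many $P$ are needed. We take $C_0$ larger than all the corresponding numbers $2/\sigma$ and $1/\omega_i$.

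If $\supp\hat f\subset\theta$, write $f=\sum f_i$ with $\hat f_i=(m_i\circ A_\theta^{-1})\hat f$. The spectrum of $Uf_i$ lies in $\cN_\delta(\phi,A_\theta\theta_i)$, so \eqref{c1} gives
\[
\|Uf\|_p^p\leq\sum c_i\Lambda(A_\theta\theta_i)\|f_i\|_p^p .
\]
Moreover $\max\{1,\omega_\phi(A_\theta\theta_i)/\delta\}\leq2\omega_i\,\omega_\phi(\theta)/\delta$. By \eqref{c2}, if \eqref{claim} holds for the boxes $A_\theta\theta_i$, then it holds for $\theta$ with the same constant. Since $\omega_\phi$ is at least halved at each step, \eqref{claim} follows by induction. This proves Theorem \ref{convex}.

\section*{Appendix}
\renewcommand{\theequation}{A.\arabic{equation}}
\setcounter{equation}{0}

In this appendix we prove \eqref{key}, with the notation of the proof of Proposition \ref{selfsim}. We assume that no polynomial $g$ as in \eqref{key} exists, and show that $d^2P$ has constant rank. Set
\[
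H=d^2P(0),\qquad M=\{Y(0):Y\in\fu\},\qquad\alpha_Y=YP=H(Y(0),\cdot)\quad(Y\in\fu).
\]
The form $H$ pairs $V_w$ only with $V_{W-w}$. A field of weight $a>0$ takes values in $\bigoplus_{w\geq a}V_w$, and its flow $e^{tY}$ is affine and polynomial in $t$. We call a weight \emph{high}, \emph{middle} or \emph{low} according as it is greater than, equal to or less than $W/2$.

\medskip\noindent{\bf Slices.}
We run through a homogeneous basis of the vectors of high weight, in order of decreasing weight. At each stage $E$ denotes the span of the vectors met so far. We will have selected $e_1,\ldots,e_j$ among them, and we set
\[
q_i=\partial_{e_i}P,\qquad S=\{q_1=\ldots=q_j=0\},\qquad\fs=\{Y\in\fu:\ \alpha_Y|_E=0\}.
\]
The $q_i$ have low degree, so they depend only on variables of low weight. The following properties are trivial at the start, when $E=\{0\}$, and will be maintained.
\begin{itemize}
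\item[(a)] $\partial_eP=0$ on $S$ for all $e\in E$, and $\fs$ is a graded Lie algebra of fields tangent to $S$.
\item[(b)] There are $X_1,\ldots,X_j\in\fu$ such that the matrix $(X_kq_i)$ is triangular with unit diagonal on $S$. In particular $S$ is a manifold of codimension $j$.
\item[(c)] Every point of $\R^d$ is reached from $S$ by flows of $\fu$. Every homogeneous polynomial annihilated by $\fs$ on $S$ coincides on $S$ with a homogeneous polynomial annihilated by $\fu$ on $\R^d$.
\end{itemize}

For a polynomial $g$ define
\[
\rk_Sg=\max_{y\in S,\ c\in\R^j}\ \rank\Big(d^2\big(g+\textstyle\sum c_iq_i\big)(y)\big|_{T_yS}\Big).
\]
This number depends only on $g|_S$. It is unchanged if we add an affine function or multiply by a non-zero constant, and it does not increase under limits of polynomials of bounded degree.

We have $P(\cdot+\sum c_ie_i)=P+\sum c_iq_i$. For $y\in S$, the Hessian of this function at $y$ maps $e_i$ to $dq_i(y)$. Hence the span of the $e_i$ is isotropic for it, and has $T_yS$ as its orthogonal space. Since the $dq_i(y)$ are independent,
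\begin{equation}\label{a1}
\rank d^2P\big(y+\textstyle\sum c_ie_i\big)=2j+\rank\Big(d^2\big(P+\sum c_iq_i\big)(y)\big|_{T_yS}\Big).
\end{equation}
So $\rk_SP\leq r-2j$. On the other hand, a polynomial $g$ annihilated by $\fu$ has rank at most $2j+\rk_Sg$. This is clear at the points of $S$, and follows elsewhere from the first part of (c). Using the second part of (c) and our assumption, we obtain:
\begin{equation}\label{a2}
\parbox{0.84\textwidth}{\emph{a homogeneous polynomial $g$ which is annihilated by $\fs$ on $S$, and satisfies $\rk_Sg\leq\rk_SP$, is constant on $S$.}}
\end{equation}

Let now $e$ be a vector of high or middle weight, such that $E$ contains all the vectors of larger weight. For $Y\in\fu$, the commutator $[\partial_e,Y]$ is a constant field with value in $E$. By (a),
\begin{equation}\label{a3}
Y\partial_eP=\partial_e\alpha_Y-[\partial_e,Y]P=\alpha_Y(e)\quad\text{on }S.
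\end{equation}
Translation by $te$ preserves the $q_i$, and changes $P$ into $P+t\partial_eP$ plus a constant. Dividing by $t$ and letting $t\to\infty$, we get $\rk_S\partial_eP\leq\rk_SP$. Hence \eqref{a2} shows that
\begin{equation}\label{a4}
\text{if }\alpha_Y(e)=0\text{ for all }Y\in\fs,\text{ then }\partial_eP=0\text{ on }S.
\end{equation}

We can now describe the passage to the next vector $e$ of the basis. If $\alpha_Y(e)=0$ for all $Y\in\fs$, we add $e$ to $E$ without selecting it. Then $S$ and $\fs$ are unchanged, and (a) persists by \eqref{a4}.

Otherwise we select $e_{j+1}=e$ and choose a homogeneous $X=X_{j+1}\in\fs$ with $\alpha_X(e)=1$. Put $q=\partial_eP$. By \eqref{a3}, each field of $\fs$ maps $q$ to a constant on $S$, and $Xq=1$ there. The new algebra $\fs'$ consists of the fields for which this constant is $0$. It contains $[\fs,\fs]$, so it is an ideal, and $\fs=\fs'\oplus\R X$. This gives (a) and (b). The map $y\mapsto e^{-q(y)X}y$ is a homogeneous polynomial retraction of $S$ onto the new slice $S'$. Composing with it, we extend any $\fs'$-invariant polynomial on $S'$ to one on $S$ which is invariant under $X$ and, $\fs'$ being an ideal, under $\fs'$. This gives (c).

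\medskip\noindent{\bf The last slice.}
Consider the stage at which $E$ contains all the vectors of high weight. Let $e$ have high or middle weight, and suppose that $H(M,e)=0$. By (a) or \eqref{a4}, $\partial_eP$ vanishes on $S$. Hence $H(e,\cdot)$ is a combination of the $dq_i(0)$. Evaluating it on the vectors $X_k(0)\in M$ and using (b), we see that the combination is trivial. Thus
\begin{equation}\label{a5}
H(M,e)=0\ \Longrightarrow\ e\in\ker H,\quad\text{for $e$ of high or middle weight.}
\end{equation}
By duality, $M+\ker H$ contains all the vectors of low or middle weight. We distinguish two cases, according to the graded subspace
\[
R=\{v\in M:\ H(v,M)=0\}.
\]

\medskip\noindent{\bf The case $R\subset\ker H$.}
A vector of low weight which is $H$-orthogonal to $M$ lies in $R+\ker H=\ker H$. So $M+\ker H$ contains the vectors of high weight too. Hence each $dq_i(0)=H(e_i,\cdot)$ equals $\alpha_Z$ for some $Z\in\fu$ of high weight. As $Z$ takes values in $E$, the function $\alpha_Z=ZP$ vanishes on $S$. Therefore $S$ is contained in its tangent space at $0$, and coincides with it: $S$ is linear.

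A vector $e$ of middle weight can be written as $Z(0)+e'$, with $Z\in\fu$ of middle weight and $e'\in\ker H$. On $S$ we have $\partial_{e'}P=0$ by \eqref{a4}, and $\partial_{Z(0)}P=ZP$ by (a). So $\partial_eP=H(e,\cdot)$ on $S$. It follows that
\[
P=G+g\quad\text{on }S,
\]
where $G$ is the quadratic form $\frac12H$ in the variables of middle weight, and $g$ is obtained from $P$ by setting the variables of high and middle weight equal to $0$. Since $G$ depends on different variables from $g$ and the $q_i$, we have $\rk_Sg\leq\rk_SP$.

We check that $\fs$ annihilates $g$ on $S$. This is clear for fields of high or middle weight. If $Y\in\fs$ has low weight, then $\alpha_Y$ has high degree and vanishes on $E$, so $YP=0$. Hence $Yg=-YG$ on $S$. The right-hand side vanishes when the variables of middle weight do, and the left-hand side does not depend on them. So $Yg=0$ on $S$.

By \eqref{a2}, $g=0$ on $S$. Since $S$ is linear, \eqref{a1} with $c=0$ shows that $d^2P$ has constant rank on $S$. By (c) the rank is constant on $\R^d$, as we wanted.

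\medskip\noindent{\bf The case $R\not\subset\ker H$.}
We show that this case is impossible. Choose a homogeneous $X\in\fu$ with $X(0)\in R\setminus\ker H$, of the largest possible weight $a$. By \eqref{a5}, $a<W/2$. We go back to the stage at which
\[
E=\bigoplus_{w\geq W-a}V_w,
\]
and from now on $S$, $\fs$ and $q_i$ refer to this stage. The $q_i$ have degree at most $a$. The algebra $\fs$ contains all the fields of $\fu$ of weight greater than $a$, so that $[X,\fs]\subset\fs$. If $Y\in\fs$ has weight at most $a$, then $\alpha_Y=0$.

Let $V'$ be the linear subspace defined by the equations $\alpha_Z=0$, for all $Z\in\fu$ of weight at least $W-a$. These fields take values in $E$, so $S\subset V'$. We claim that $X$ and the fields of $\fs$ are tangent to $V'$. Indeed, let $Z$ be as above, so that $\alpha_Z$ has degree at most $a$. A field of weight greater than $a$ annihilates $\alpha_Z$. If $Y\in\fs$ has weight at most $a$, then
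\[
Y\alpha_Z=Z\alpha_Y+\alpha_{[Y,Z]}=\alpha_{[Y,Z]},
\]
which vanishes on $V'$. Finally $X\alpha_Z$ is a constant, equal to $H(Z(0),X(0))=0$.

Choose homogeneous $Z_1,\ldots,Z_s\in\fu$ such that the $\alpha_{Z_i}$ form a basis of the span of the $\alpha_Z$ with $Z$ of weight in $(a,W-a)$. Let $D$ be the span of the $Z_i(0)$. By the maximality of $a$, the form $H$ is non-degenerate on $D$. Moreover $D\subset V'$, and the $q_i$ are constant in the directions of $D$.

We first prove that
\begin{equation}\label{a6}
s+\rk_S0\leq\rk_SP .
\end{equation}
By homogeneity, the maximum defining $\rk_S0$ is attained at a point $y$ so close to $0$ that $d^2P(y)$ is non-degenerate on $D$. Let $J=\sum c_id^2q_i(y)$ attain it, and let $D'\subset T_yS$ be a subspace of dimension $\rk_S0$ on which $J$ is non-degenerate. Since $D\subset T_yS\cap\ker J$, the form $d^2P(y)+tJ$ is non-degenerate on $D\oplus D'$ for large $t$. This proves \eqref{a6}.

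Next we construct a polynomial $f$ on $V'$, of rank at most $s$, such that $P-f$ is annihilated by $\fs$. The group generated by $\fs$ acts on the affine functions on $V'$ by
\[
A\cdot\ell=(P-P\circ A^{-1})+\ell\circ A^{-1}.
\]
The tangent space at $0$ to the orbit of $0$ consists of the restrictions of the $\alpha_Y$, $Y\in\fs$. So it has the $\alpha_{Z_i}$ as a basis, and the orbit is locally parametrized by
\[
\ell_t=P-P\circ e^{-Z_t},\qquad Z_t=\textstyle\sum t_iZ_i,\quad t\in\R^s .
\]
We have $\ell_t(0)=-\frac12H(Z_t(0),Z_t(0))+O(|t|^3)$. Hence, for $x\in V'$ near $0$, the function $t\mapsto\ell_t(x)$ has a unique critical point $t(x)$ near $0$, which depends analytically on $x$. Put $f(x)=\ell_{t(x)}(x)$, with $f=0$ if $s=0$.

If $t_i$ is given the weight of $Z_i$, then $\ell_t(x)$ is homogeneous of degree $W$ in $(t,x)$. So the analytic germ $f$ is homogeneous of degree $W$, and is therefore a polynomial. Since $df(x)=d\ell_{t(x)}$, the Hessian of $f$ has rank at most $s$. At the origin $df$ vanishes, and the range of the Hessian lies in the span of the $\alpha_{Z_i}$. Finally, $f(x)$ is the critical value of $\ell\mapsto\ell(x)$ on the orbit. This gives $f=(P-P\circ A^{-1})+f\circ A^{-1}$ for $A$ near the identity, which means that $P-f$ is annihilated by $\fs$ on $V'$.

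Since $[X,\fs]\subset\fs$, the homogeneous polynomials $g_l=X^l(P-f)/l!$ on $V'$ are also annihilated by $\fs$. We extend functions from $V'$ to $\R^d$ by means of a graded linear projection, which does not affect ranks. For $\kappa\in\R$ we have, on $V'$,
\begin{equation}\label{a7}
-f+\sum_{l\geq1}\kappa^lg_l=(P\circ e^{\kappa X}-P)-f\circ e^{\kappa X}.
\end{equation}
The term in parentheses is affine, and the last term has rank at most $s$. Hence $\rk_S$ of the left-hand side of \eqref{a7} is at most $s+\rk_S0$, and so at most $\rk_SP$ by \eqref{a6}.

The polynomial $g_1=\alpha_X-Xf$ is not constant on $S$. Indeed, there is $e\in V_{W-a}$ with $\alpha_X(e)\neq0$, and the line $\R e$ lies in $S$. Since $\alpha_{Z_i}(e)=0$ for all $i$, we have $\partial_e(Xf)(0)=d^2f(0)(X(0),e)=0$, so that $\partial_eg_1(0)\neq0$.

Let $l\geq1$ be the largest index for which $g_l$ is not constant on $S$. Drop from \eqref{a7} the terms of higher index, which are constant on $S$, divide by $\kappa^l$, and let $\kappa\to\infty$. We obtain $\rk_Sg_l\leq\rk_SP$, which contradicts \eqref{a2}.

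This concludes the proof of \eqref{key}.

\begin{thebibliography}{99}

\bibitem{bcr} J. Bochnak, M. Coste and M.-F. Roy, \emph{Real Algebraic Geometry}, Springer, Berlin, 1998.

\bibitem{bd15} J. Bourgain and C. Demeter, The proof of the $l^2$ decoupling conjecture, \emph{Ann. of Math.} 182 (2015), 351--389.

\bibitem{bd17} J. Bourgain and C. Demeter, Decouplings for curves and hypersurfaces with nonzero Gaussian curvature, \emph{J. Anal. Math.} 133 (2017), 279--311.

\bibitem{federer} H. Federer, The singular sets of area minimizing rectifiable currents with codimension one and of area minimizing flat chains modulo two with arbitrary codimension, \emph{Bull. Amer. Math. Soc.} 76 (1970), 767--771.

\bibitem{hn} P. Hartman and L. Nirenberg, On spherical image maps whose Jacobians do not change sign, \emph{Amer. J. Math.} 81 (1959), 901--920.

\bibitem{kemp} D. Kemp, Decouplings for surfaces of zero curvature, preprint.

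\bibitem{ly1} J. Li and T. Yang, Decoupling for smooth surfaces in $\R^3$, arXiv:2110.08441.

\bibitem{ly2} J. Li and T. Yang, Two principles of decoupling, arXiv:2407.16108.

\bibitem{ly3} J. Li and T. Yang, Decoupling for degenerate hypersurfaces, arXiv:2507.02134.

\bibitem{nicola} F. Nicola, Boundedness of Fourier integral operators on Fourier Lebesgue spaces and affine fibrations, arXiv:0805.4122.

\bibitem{ps} M. Pramanik and A. Seeger, $L^p$ regularity of averages over curves and bounds for associated maximal operators, \emph{Amer. J. Math.} 129 (2007), 61--103.

\bibitem{ruz} M. Ruzhansky, Singularities of affine fibrations in the regularity theory of Fourier integral operators, \emph{Russian Math. Surveys} 55 (2000), 93--161.

\bibitem{sss} A. Seeger, C. D. Sogge and E. M. Stein, Regularity properties of Fourier integral operators, \emph{Ann. of Math.} 134 (1991), 231--251.

\bibitem{sogge} C. D. Sogge, Propagation of singularities and maximal functions in the plane, \emph{Invent. Math.} 104 (1991), 349--376.

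\bibitem{wolff} T. Wolff, Local smoothing type estimates on $L^p$ for large $p$, \emph{Geom. Funct. Anal.} 10 (2000), 1237--1288.

\end{thebibliography}

\end{document}
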